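\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\B{\mathbb{B}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ip}[2]{\langle #1 , #2 \rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\numberwithin{equation}{section}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{eg}[subsection]{Example}

\title[A dimension-free corona theorem]{The corona theorem for Drury-Arveson space in infinitely many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Costea, Sawyer and Wick extended Carleson's corona theorem to the multiplier algebra of Drury-Arveson space in finitely many variables. We prove the corona theorem with a bound that does not depend on the number of variables. Consequently the open unit ball of $\ell^2$ is dense in the maximal ideal space of the multiplier algebra of $H^2_\infty$, the universal complete Nevanlinna-Pick space.

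The proof uses no $\overline{\partial}$-equations. An inverse theorem for products of symmetric tensors solves the problem in a large weighted space. The solution is then transferred to Drury-Arveson space one scale at a time, using Herglotz-Schur functions obtained from the Cuntz-Toeplitz operator system.
\end{abstract}

\maketitle

\noindent {\it Key words and phrases}: Drury-Arveson space, corona theorem, multiplier algebra, complete Nevanlinna-Pick kernel, Herglotz-Schur class, symmetric tensors

\vspace{3mm}
\noindent {\it 2020 Mathematics Subject Classification} --- 46E22, 46J15, 30H80, 47B32, 47A13

\section{Introduction}

For $d \in \N \cup \{\infty\}$ let $\B^d$ be the open unit ball of $\C^d$, where $\C^\infty := \ell^2$. Drury-Arveson space $H^2_d$ consists of analytic functions on $\B^d$ and is determined by its reproducing kernel
$$ k(z,w) = \frac{1}{1-zw^*}; \qquad zw^* := \sum_j z_j \overline{w_j}. $$
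We denote its multiplier algebra by $H^\infty_d$, multiplication by $f$ by $M_f$, and the norm of this operator by $\|f\|_M$. Inner products are linear in the first argument.

For $d=1$ the multiplier norm is the supremum norm. For $d>1$ the two norms are not comparable \cite{Drury,Arv}. This gap shapes the Aleksandrov-Clark theory of Jury and Martin \cite{Jury,JM}. Their Herglotz-Schur functions are defined by an operator inequality, and are represented by positive functionals on a subsystem of the Cuntz-Toeplitz operator system instead of by measures. One would like to know how much of the operator theory of multipliers is still determined by their values. The corona problem asks this for the spectral theory.

\subsection{The corona problem in the classical ($d=1$) case}

Call a row $F = (f_1, \dots, f_n)$ of elements of $H^\infty_d$ a \emph{$\delta$-corona row} if
$$ \sum_{i=1}^n \|f_i\|_M^2 \le 1 \qquad \mbox{and} \qquad |F(z)|^2 := \sum_{i=1}^n |f_i(z)|^2 \ge \delta^2 > 0; \quad z \in \B^d. $$
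Carleson \cite{Carleson} proved that when $d=1$, every such row satisfies $\sum f_i g_i = 1$ for some multipliers $g_i$ whose norms are bounded in terms of $n$ and $\delta$. In particular the disk is dense in the maximal ideal space of $H^\infty$.

\subsection{The several variable case}

Costea, Sawyer and Wick \cite{CSW} proved the corona theorem for $H^\infty_d$ when $d<\infty$. Shorter proofs for a single function are in \cite{FX,RS}. These arguments describe $H^2_d$ as a Sobolev space whose order grows with $d$, and their bounds depend on $d$.

The case $d=\infty$ has a special role. By a theorem of Agler and McCarthy \cite{AM00}, the multiplier algebra of every separable irreducible complete Nevanlinna-Pick space is a quotient of $H^\infty_\infty$. The corona theorem fails for some of these spaces, even for a rotation invariant space on the disk \cite{AHMR}. To our knowledge the corona problem for $H^\infty_\infty$ itself has remained open, even for a single function. We solve it.

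\begin{thm}{(Dimension-free corona theorem)} \label{main}
For every $n \in \N$ and $\delta>0$ there is a constant $C(n,\delta)$ with the following property. If $1 \le d \le \infty$ and $(f_1,\dots,f_n)$ is a $\delta$-corona row in $H^\infty_d$, then there are $g_1,\dots,g_n \in H^\infty_d$ with
$$ f_1 g_1 + \dots + f_n g_n = 1 \qquad \mbox{and} \qquad \|g_i\|_M \le C(n,\delta). $$
\end{thm}

The proof uses neither Carleson's theorem nor \cite{CSW}. It does not give an explicit constant. We show in Section \ref{examples} that $C(1,\delta) \ge \exp(\delta^{-2}/64)$ for $\delta \le 1/4$, so no bound by a power of $1/\delta$ is possible.

\subsection{Outline}

In Section \ref{tensors} we show that if the product of two homogeneous polynomials of high degree is not very small, then they correlate with a power of a linear form. The tools come from quantum information theory: the swap identities behind the product test of Harrow and Montanaro \cite{HM}, and Gaussian reweighting as used by Barak, Kothari and Steurer \cite{BKS}.

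Section \ref{weighted} combines this with a maximum principle. The conclusion is that $M_F$ is surjective, with a uniform bound, on the space with kernel $k^\alpha$, where $\alpha$ depends only on $\delta$. This is a dimension-free relative of Quillen's positivity theorem \cite{Quillen}.

Sections \ref{majorants} and \ref{corona} lower the exponent from $\alpha$ to $1$. We solve the equation in one dyadic range of degrees at a time. After each step we multiply by the exponential of a negative multiple of a Herglotz-Schur function, so that the errors do not accumulate. Damping by analytic exponentials goes back to Jones \cite{Jones}. Our Herglotz-Schur functions are found by passing to the full Cuntz-Toeplitz operator system, in the spirit of \cite{JM}. Section \ref{corona} ends with some consequences, and Section \ref{examples} contains the lower bound.

\subsection{Multipliers and the full Fock space}

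We quote two theorems. The first is the Toeplitz corona theorem \cite{BTV,AMbook}.

\begin{thm} \label{toeplitz}
Let $1 \le d \le \infty$, let $F$ be a finite row of elements of $H^\infty_d$, and let $c>0$. Suppose that $(F(z)F(w)^* - c^2)k(z,w)$ is a positive kernel, or equivalently that $M_F M_F^* \ge c^2 I$. Then $FG=1$ for a column multiplier $G$ of norm at most $1/c$.
\end{thm}

From now on $d<\infty$ unless stated otherwise. \emph{No constant will depend on $d$.} Identify $H^2_d$ with the symmetric part of the full Fock space $F^2_d$ over $\C^d$. The left creation operators $L_1,\dots,L_d$ satisfy $L_i^*L_j = \delta_{ij}I$. Let $F^\infty_d$ be the unital weak operator closed algebra they generate. Compression to $H^2_d$ takes a polynomial in $L$ to multiplication by the corresponding polynomial in $z$. The second theorem is due to Davidson and Pitts \cite{DP} and to Arias and Popescu \cite{AP}.

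\begin{thm} \label{lift}
For each $f \in H^\infty_d$, $M_f$ is the compression to $H^2_d$ of an element of $F^\infty_d$ of norm $\|f\|_M$.
\end{thm}

\subsection{Weighted spaces}

A norm without a subscript is that of $H^2_d$, or of a direct sum of copies of it. Let $\cP_m \subset H^2_d$ be the homogeneous polynomials of degree $m$. The radial derivative $R$ acts on $\cP_m$ as multiplication by $m$. Let $\cO$ be the algebra of functions analytic in a neighbourhood of the closed ball. Their homogeneous expansions converge in multiplier norm.

For an integer $\alpha \ge 1$ let $\cH_\alpha$ be the space with kernel $k^\alpha$. For a homogeneous expansion $x = \sum x_m$,
$$ \|x\|_\alpha^2 = \sum_m \frac{\|x_m\|^2}{c_\alpha(m)}; \qquad c_\alpha(m) := \binom{m+\alpha-1}{m}. $$
Put $\kappa_w(z) := \sqrt{1-|w|^2}\, k(z,w)$. The following facts are standard; see \cite{Hartz} for background.
\begin{enumerate}
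\item[(a)] By the Schur product theorem, $\|fg\|_{\alpha+\beta} \le \|f\|_\alpha \|g\|_\beta$. For the same reason, a scalar or row multiplier from $\cH_\alpha$ to $\cH_{\alpha'}$ is a multiplier from $\cH_{\alpha+\beta}$ to $\cH_{\alpha'+\beta}$ of no greater norm.
\item[(b)] Let $\varphi_w$ be the involutive automorphism of $\B^d$ exchanging $0$ and $w$. Then $x \mapsto \kappa_w^\alpha \cdot (x \circ \varphi_w)$ is unitary on $\cH_\alpha$. It intertwines $M_f$ with $M_{f\circ\varphi_w}$ and takes $\kappa_v^\alpha$ to a unimodular multiple of $\kappa_{\varphi_w(v)}^\alpha$.
\item[(c)] On $\cH_\alpha$ the operators $[M_{z_i}^*, M_{z_j}]$ and $I - \sum M_{z_j}M_{z_j}^*$ are compact.
\end{enumerate}

Let $(e_i)$ be an orthonormal basis of $\cP_j$. Since $\sum e_i(z)\overline{e_i(w)} = (zw^*)^j$, the operator $\sum M_{e_i}M_{e_i}^*$ on $H^2_d$ is the projection onto the degrees $\ge j$. Thus $(e_i)$ is a contractive row multiplier. Moreover each $p \in \cP_m$ with $m \ge j$ can be written as $\sum e_i p_i$, where $p_i \in \cP_{m-j}$ and $\sum \|p_i\|^2 = \|p\|^2$. By (a), $\|px\|_\alpha^2 \le \sum \|p_i x\|_\alpha^2$. Therefore
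\begin{equation} \label{lower}
\|px\|_\alpha \le \|p\| \max \{ \|p'x\|_\alpha : p' \in \cP_{m'}, \ \|p'\|=1 \}; \qquad p \in \cP_m, \ 0 \le m' \le m.
\end{equation}
In particular $\|p\|_M = \|p\|$ for homogeneous $p$.

\begin{lemma} \label{deriv}
If $F$ is a contractive row multiplier of $H^2_d$, then $R^jF$ is a multiplier from $\cH_\alpha$ to $\cH_{\alpha+2j}$. Its norm is at most a constant depending only on $j$.
\end{lemma}
\begin{proof}
By (a) we may take $\alpha=1$. The formula for the norm gives $\|Rx\|_{\beta+2}^2 \le \beta(\beta+1)\|x\|_\beta^2$ for all $\beta \ge 1$. The lemma follows by induction from (a) and the identity
$$ (R^{j+1}F)G = R\big((R^jF)G\big) - (R^jF)RG. \qedhere $$
\end{proof}

\section{Products of symmetric tensors} \label{tensors}

In this section all adjoints are taken in $H^2_d$. The space $\cP_s$ is the space of symmetric tensors in $(\C^d)^{\otimes s}$. The product $pq$ is the symmetrization of $p \otimes q$, and $M_p^*$ is contraction against $p$. For $q \in \cP_s$ and $0 \le j \le s$, let $\rho_j(q)$ be the partial trace of the rank one operator $\ip{\cdot}{q}q$ over $s-j$ of the tensor factors. This is a positive operator of trace $\|q\|^2$, supported on $\cP_j$, and
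$$ \ip{\rho_j(q)p}{p} = \|M_p^*q\|^2; \qquad p \in \cP_j. $$
We measure the correlation of $q$ with powers of linear forms by
$$ \tau_j(q) := \max \{ \|M_{\ell^j}^*q\| : \ell \in \cP_1, \ \|\ell\|=1 \}. $$
This is non-increasing in $j$, and $\tau_j(M_p^*q) \le \|p\|\tau_j(q)$ for homogeneous $p$.

Recall that $\tr(\Sigma (A \otimes B)) = \tr(AB)$ when $\Sigma$ is the flip. Hence, if $\Sigma_j$ exchanges $j$ tensor factors of $p$ with $j$ tensor factors of $q$,
\begin{equation} \label{swap}
\ip{\Sigma_j (p \otimes q)}{p \otimes q} = \tr\big(\rho_j(p)\rho_j(q)\big).
\end{equation}

\begin{lemma} \label{split}
Let $m \ge 1$ and let $p,q$ be homogeneous, of norm at most $1$ and degree at least $4m$.
\begin{enumerate}
\item[(i)] There are homogeneous unit vectors $q',q''$ of degree at least $m$, with $\deg q' + \deg q'' = \deg q$, such that $\|pq\|^2 \le |\ip{q}{q'q''}|^2 + 2e^{-m/2}$.
\item[(ii)] If $\ell \in \cP_1$ is a unit vector, then $\|\ell^{4m}q\|^2 \le \tau_m(q)^2 + 2e^{-m/2}$.
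\end{enumerate}
\end{lemma}
\begin{proof}
By (\ref{lower}) we may assume that $\deg p = 4m$. Let $s = \deg q$. The number $\|pq\|^2$ is the average of $\ip{\pi(p\otimes q)}{p \otimes q}$ over all permutations $\pi$ of the $4m+s$ factors. Since $p$ and $q$ are symmetric, this inner product depends only on the number $J$ of factors of $p$ that $\pi$ moves to positions of $q$. By (\ref{swap}),
$$ \|pq\|^2 = \E \tr\big(\rho_J(p)\rho_J(q)\big). $$
The variable $J$ is hypergeometric, with sample size $4m$ and mean $4ms/(4m+s) \in [2m, s/2]$. Hoeffding's inequality for sampling without replacement \cite{Hoeffding} says that $|J - \E J| \ge m$ with probability at most $2e^{-m/2}$. Each trace is at most $1$, so
$$ \|pq\|^2 \le \max_{m \le j \le \min(4m,s-m)} \tr\big(\rho_j(p)\rho_j(q)\big) + 2e^{-m/2}. $$
The trace is at most $\|\rho_j(q)\|$, which is the maximum of $|\ip{q}{q'q''}|^2$ over unit vectors $q' \in \cP_j$ and $q'' \in \cP_{s-j}$. This gives (i). For $p=\ell^{4m}$ the trace equals $\|M_{\ell^j}^*q\|^2$, which gives (ii).
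\end{proof}

\begin{lemma} \label{gauss}
Let $T \ge 2$ be even. Let $v,q$ be homogeneous of norm at most $1$, with $\deg q \ge T$. Suppose that $|\ip{v}{q_2q_3}| \ge \eta > 0$ for homogeneous unit vectors $q_2,q_3$ of degree at least $T$. Put
$$ \theta := \frac{\eta^4}{T+1}, \qquad \epsilon := \frac{1}{T}\log\frac{1}{\theta}. $$
Then there are a homogeneous polynomial $g$ and a unit vector $\ell \in \cP_1$ such that
$$ \|M_g^*v\|^4 > \frac{\theta}{4}\|M_g^*q\|^4 \qquad \mbox{and} \qquad \|M_{\ell^m}^*M_g^*v\|^2 \ge (1-8\epsilon m)\|M_g^*v\|^2; \quad m \le T. $$
\end{lemma}
\begin{proof}
For homogeneous $h$ put $P_j(h) := \tr \rho_j(h)^2$, so that $0 \le P_j(h) \le P_0(h) = \|h\|^4$. Let $\ell_1,\ell_2,\dots$ be independent standard complex Gaussian vectors in $\cP_1$, and write $h^{(t)} := M_{\ell_1\cdots\ell_t}^*h$. By Wick's formula, the tensor square of $\ip{\cdot}{\ell_1}\ell_1$ has expectation $I + \Sigma$. With (\ref{swap}) this gives $\E P_j(h^{(1)}) = P_j(h) + P_{j+1}(h)$. Hence
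\begin{equation} \label{binomial}
\E P_j(h^{(t)}) = \sum_{i=0}^t \binom{t}{i}P_{j+i}(h); \qquad j+t \le \deg h.
\end{equation}

Let $A_t := 2^{-t}\E\|v^{(t)}\|^4$. Then $A_0 \le 1$ and
$$ 2^{t+1}(A_t - A_{t+1}) = \E\big(P_0(v^{(t)}) - P_1(v^{(t)})\big) \ge 0. $$
For $s = \deg q_2$ the hypothesis gives $P_s(v) \ge \eta^4$. Taking $t=T$ and $j = s-T/2$ in (\ref{binomial}), we get
$$ A_T \ge 2^{-T}\E P_j(v^{(T)}) \ge 2^{-T}\binom{T}{T/2}\eta^4 \ge \theta. $$
Since $\theta^{1/T} \ge 1-\epsilon$, there is a $t<T$ with $A_{t+1} \ge (1-\epsilon)A_t$. Also $A_t \ge \theta$, and $\E\|q^{(t)}\|^4 \le 2^t$ by (\ref{binomial}). Therefore
$$ \E\left( \frac{P_0(v^{(t)}) - P_1(v^{(t)})}{8\epsilon} + \frac{\theta}{4}\|q^{(t)}\|^4 \right) \le \frac12 \E\|v^{(t)}\|^4. $$
Fix an outcome for which the expression in brackets is strictly less than $\|v^{(t)}\|^4$, and let $g = \ell_1\cdots\ell_t$. The first assertion then holds, and $P_1(v^{(t)}) \ge (1-8\epsilon)\|v^{(t)}\|^4$.

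It follows that $\rho_1(v^{(t)})$ has a unit eigenvector $\ell$ with eigenvalue at least $(1-8\epsilon)\|v^{(t)}\|^2$. Let $\Pi_i$ be the projection onto $\ell$ in the $i$th tensor factor, and note that $\deg v^{(t)} \ge T$. We have $\|M_{\ell^m}^*v^{(t)}\| = \|\Pi_1\cdots\Pi_m v^{(t)}\|$ and $I - \Pi_1\cdots\Pi_m \le \sum_{i \le m}(I-\Pi_i)$. This proves the second assertion.
\end{proof}

\begin{prop}{(Inverse theorem)} \label{inverse}
There is an absolute constant $k_0$ such that the following holds for all integers $k \ge k_0$. If $p,q$ are homogeneous, of norm at most $1$ and degree at least $32k^2$, and $\|pq\| \ge k^{-9}$, then $\tau_k(q) \ge k^{-37}$.
\end{prop}
\begin{proof}
Throughout, $k$ is large enough that the exponential terms in Lemma \ref{split} are negligible. That lemma, with $m = 8k^2$, gives a homogeneous unit vector $q'$ such that $w := M_{q'}^*q$ has norm at least $k^{-9}/2$. Both $q'$ and $w$ have degree at least $8k^2$, and
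$$ \|q'w\| \ge \ip{q'w}{q} = \|w\|^2 \ge k^{-18}/4. $$
Apply the lemma to $q'$ and $w$ with $m = T := 2k^2$. We obtain homogeneous unit vectors $q_2,q_3$ of degree at least $T$ with $|\ip{q}{q'q_2q_3}| = |\ip{w}{q_2q_3}| \ge k^{-18}/8$.

Put $q_1 := M_{q_2q_3}^*q$ and $v := M_{q_1}^*q$. Both have norm at most $1$, $\deg q_1 = \deg q'$, and
$$ \ip{v}{q_2q_3} = \|q_1\|^2 \ge \eta := k^{-36}/64. $$
Apply Lemma \ref{gauss}. Here $\sqrt{\theta} \ge ck^{-73}$ for an absolute $c>0$, and $32k\epsilon \le 1/2$ for large $k$. Hence
$$ \|\ell^{4k}q_1\|^2\|M_g^*q\|^2 \ge \|M_{\ell^{4k}}^*M_g^*v\|^2 \ge \frac12\|M_g^*v\|^2 > \frac{\sqrt\theta}{4}\|M_g^*q\|^2. $$
So $\|\ell^{4k}q_1\|^2 > \sqrt\theta/4$. By Lemma \ref{split}(ii),
$$ \tau_k(q)^2 \ge \tau_k(q_1)^2 \ge \frac{c}{4}k^{-73} - 2e^{-k/2} \ge k^{-74}. \qedhere $$
\end{proof}

\section{Aleksandrov-Clark moments and the corona problem in $\cH_\alpha$} \label{weighted}

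When the adjoint of a multiplier is applied to a vector of $\cH_\alpha$, it is the adjoint in $\cH_\alpha$. Given a unit vector $x \in \cH_\alpha$, define $\gamma_s \in \cP_s$ by
$$ \ip{q}{\gamma_s} = \ip{qx}{x}_\alpha; \qquad q \in \cP_s. $$
By (\ref{lower}), $\|\gamma_s\| \le 1$. In the language of \cite{JM}, these are the moments of the Aleksandrov-Clark functional with Herglotz-Schur function $1 + 2\sum_{s\ge1}\gamma_s$. We first give a condition under which this functional is close to evaluation at the origin.

\begin{defn}
Let $\beta \in \N$. A unit vector $x \in \cH_\alpha$ is \emph{$\beta$-diffuse} if $\|M_{\kappa_w^\beta}^*x\|_\alpha \le 1$ for every $w \in \B^d$.
\end{defn}

\begin{prop} \label{diffuse}
For every $\epsilon>0$ there is a $\beta$, depending only on $\epsilon$, such that $\sum_{s \ge 1}\|\gamma_s\|^2 \le \epsilon^2$ whenever $\alpha \ge \beta$ and $x \in \cH_\alpha$ is $\beta$-diffuse.
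\end{prop}
\begin{proof}
Assume $\beta \ge 80$ and let $\ell \in \cP_1$ be a unit vector. We have $(1-\lambda\ell)^{-\beta} = \sum_k c_\beta(k)\lambda^k\ell^k$. Cauchy's estimate on the circle $|\lambda|^2=t$ and the hypothesis give
$$ c_\beta(k)^2\, t^k(1-t)^\beta\, \|M_{\ell^k}^*x\|_\alpha^2 \le 1; \qquad 0<t<1. $$
For $k=1$ and $t = 1/(\beta+1)$ this yields $\|M_\ell^*x\|_\alpha^2 \le 3/\beta$. Integrating in $t$ instead, we obtain
\begin{equation} \label{frostman}
\|M_{\ell^k}^*x\|_\alpha^2 \le (k+\beta+1)^3\binom{k+\beta}{k}^{-1} \le Ck^{-77}; \qquad k \ge 80.
\end{equation}
Here $C$ is absolute, because $\binom{k+\beta}{k} \ge \binom{k+\beta}{80}$.

Direct computation on monomials shows that $[M_{z_1}^*,M_{z_1}] \le \alpha^{-1}I$ on $\cH_\alpha$. By unitary invariance the same holds for $M_\ell$. So (\ref{lower}) with $m'=1$ gives
\begin{equation} \label{smalls}
\|\gamma_s\|^2 \le \max_\ell \|\ell x\|_\alpha^2 \le \frac{3}{\beta} + \frac{1}{\alpha} \le \frac{4}{\beta}; \qquad s \ge 1.
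\end{equation}

We claim that $\|\gamma_s\| \le 1/s$ for all $s$ larger than an absolute constant $s_0$. Let $k = \lfloor s^{1/4} \rfloor$. For $q \in \cP_{s-k}$ we have $\ip{\ell^kq}{\gamma_s} = \ip{qx}{M_{\ell^k}^*x}_\alpha$. Thus (\ref{frostman}) shows that $\tau_k(\gamma_s) < k^{-37}$ when $s$ is large. Since $\|\gamma_s\|^2 = \ip{\gamma_sx}{x}_\alpha$,
$$ \|\gamma_s\|^4 \le \|\gamma_sx\|_\alpha^2 = \sum_m \frac{c_\alpha(m)}{c_\alpha(m+s)}\cdot\frac{\|\gamma_sx_m\|^2}{c_\alpha(m)}. $$
If $m \ge 32k^2$, Proposition \ref{inverse} gives $\|\gamma_sx_m\| \le k^{-9}\|x_m\| \le s^{-2}\|x_m\|$. If $m<32k^2$, then $\|\gamma_s x_m\| \le \|x_m\|$ and
$$ \frac{c_\alpha(m)}{c_\alpha(m+s)} = \prod_{i=1}^{\alpha-1}\frac{m+i}{m+s+i} \le \left(\frac{32\sqrt{s}+10}{s}\right)^{10} \le s^{-4}. $$
Hence $\|\gamma_s\|^4 \le s^{-4}$, as claimed.

Together with (\ref{smalls}), this bounds $\sum_{s\ge1}\|\gamma_s\|^2$ by $4S/\beta + 1/S$ for every integer $S \ge s_0$. Choose $S$ large, and then $\beta$.
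\end{proof}

\begin{thm} \label{bergman}
For every $\delta>0$ there is an integer $A = A(\delta) \ge 3$ such that $M_FM_F^* \ge (\delta/3)^2I$ on $\cH_A$ for every $\delta$-corona row $F$ with entries in $\cO$.
\end{thm}
\begin{proof}
Take $\beta$ from Proposition \ref{diffuse} with $\epsilon = \delta/2$. Let $A = \alpha+\beta$, where $\alpha \ge \beta$ will be chosen below. Let $E$ be the minimum of the spectrum of $M_FM_F^*$ on $\cH_A$. We may assume that $E<\delta^2$. By (c), the images of the $M_{z_j}$ in the Calkin algebra are commuting normal elements with joint spectrum in the sphere. So the essential spectrum of $M_FM_F^*$ lies in $[\delta^2,1]$, and there is a non-zero $\psi \in \cH_A$ with $M_FM_F^*\psi = E\psi$.

By (a), multiplication by $\kappa_w^\beta$ is a contraction $J_w : \cH_\alpha \to \cH_A$. The function $w \mapsto \|J_w^*\psi\|_\alpha$ is continuous and tends to $0$ as $|w| \to 1$. Indeed this is clear for finite sums of kernel functions, and these are dense. The function therefore attains its maximum at some $w_0$. By (b), after replacing $F$ with $F \circ \varphi_{w_0}$ and $\psi$ with its unitary image, we may assume that $w_0=0$.

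The inclusion $J_0$ has dense range, so we can normalize $\psi$ to make $x := J_0^*\psi$ a unit vector. Since $J_w = J_0M_{\kappa_w^\beta}$, the maximality says exactly that $x$ is $\beta$-diffuse.

Next we show that $\xi := M_F^*x = J_0^*M_F^*\psi$ satisfies $\|\xi\|_\alpha^2 \le E + C_\beta/\alpha$. On $\cP_m$ the operator $J_0^*$ is division by
$$ Q(m) := \frac{c_{\alpha+\beta}(m)}{c_\alpha(m)} = \prod_{i=0}^{\beta-1}\frac{m+\alpha+i}{\alpha+i}. $$
As an identity of power series, the eigenvalue equation therefore reads $F\,Q(R)\xi = E\,Q(R)x$. Apply Taylor's formula $Q(m) = \sum_j Q^{(j)}(m+s)(-s)^j/j!$ to the product of the degree $s$ part of $F$ and the degree $m$ part of $\xi$. This gives
\begin{equation} \label{taylor}
Ex = F\xi + \sum_{j=1}^\beta \frac{(-1)^j}{j!}\,\frac{Q^{(j)}}{Q}(R)\big((R^jF)\xi\big).
\end{equation}
We have $0 \le Q^{(j)}(m)/Q(m) \le \beta^j(m+\alpha)^{-j}$ and $c_{\alpha+2j}(m)/c_\alpha(m) \le (1+m/\alpha)^{2j}$. Hence $(Q^{(j)}/Q)(R)$ maps $\cH_{\alpha+2j}$ into $\cH_\alpha$ with norm at most $(\beta/\alpha)^j$. Since $\|\xi\|_\alpha \le 1$, Lemma \ref{deriv} shows that the sum in (\ref{taylor}) has $\cH_\alpha$-norm at most $C_\beta/\alpha$, where $C_\beta$ depends only on $\beta$. Pairing (\ref{taylor}) with $x$ gives the stated bound on $\xi$.

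Finally let $f := F\,F(0)^*/|F(0)|$. Then $\|f\| \le 1$, $f(0) \ge \delta$ and $|\ip{fx}{x}_\alpha| \le \|\xi\|_\alpha$. By Proposition \ref{diffuse} and the Cauchy-Schwarz inequality,
$$ |\ip{fx}{x}_\alpha - f(0)| = \Big|\sum_{s\ge1}\ip{f}{\gamma_s}\Big| \le \frac{\delta}{2}. $$
Thus $\|\xi\|_\alpha \ge \delta/2$ and $E \ge \delta^2/4 - C_\beta/\alpha$. Choose $\alpha$ so that the right side is at least $\delta^2/9$.
\end{proof}

\section{Herglotz majorants from the Cuntz-Toeplitz operator system} \label{majorants}

Until the end of the proof of Proposition \ref{surjective}, we fix
$$ F(z) = F_\circ(\rho z), $$
where $0<\rho<1$ and $F_\circ$ is a $\delta$-corona row of length $n$. The dilations and rotations $e^{-\zeta R}$, $\re \zeta \ge 0$, do not increase multiplier norms. So $F$ is a $\delta$-corona row with entries in $\cO$. The letter $C$ denotes constants depending only on $n$ and $\delta$. For $j \ge 0$ put
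$$ y_j := 2^{-j}, \qquad D_j := e^{-y_jR}, \qquad \|G\|_{(j)} := y_j\|(1+R)G\|. $$

\begin{lemma} \label{schwarz}
There is an absolute constant $C_0$ such that, for every contractive scalar multiplier $\varphi$, every finite column $G$ of elements of $H^2_d$, and all $s,s' \in \{1,2\}$,
$$ y_j\|(RD_j^{s'}\varphi)G\| \le C_0\big(\|G\|^2 - \|(D_j^s\varphi)G\|^2\big)^{1/2}. $$
\end{lemma}
\begin{proof}
The Hilbert space valued function $f(\zeta) := (e^{-\zeta y_jR}\varphi)G$ is analytic in the right half-plane and bounded by $\|G\|$. The left side of the inequality is $\|f'(s')\|$. Transfer $f$ to the disk by $\lambda = (\zeta-s)/(\zeta+s)$. The squared Hardy space norm of $f-f(s)$ is then at most $\|G\|^2 - \|f(s)\|^2$. The point $s'$ corresponds to some $|\lambda| \le 1/3$, so Cauchy's estimate finishes the proof.
\end{proof}

Fix an integer $K \ge \max(2,4C_0)$. Call a smooth function $\sigma$ on $\R$ \emph{admissible} if it is supported in $[-4K,4K]$ and $\sigma(0)=0$.

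A multiplier $W$ belongs to the Herglotz-Schur class precisely when $\re M_W \ge 0$. The next result dominates the part of $F$ at each scale by such a function. Part (ii) is a Carleson condition, and it is for this that we need the non-commutative lift of $F$.

\begin{prop} \label{herglotz}
There are $W_j \in \cO$, $j \ge 0$, with $\re M_{W_j} \ge 0$ and $\sum\|W_j\|_M<\infty$, such that the functions $V_j := D_jW_j$ have the following properties.
\begin{enumerate}
\item[(i)] For all admissible $\sigma$ and all $G \in H^2_d \otimes \C^n$,
$$ \|(\sigma(y_jR)F)G\|^2 \le C\|\sigma\|_{C^2}^2 \re\ip{V_jG}{G}. $$
\item[(ii)] For every $j$, $\ 0 \le \sum_{l \ge j}\re M_{D_jV_l} \le CI$.
\end{enumerate}
\end{prop}
\begin{proof}
Lift the entries of $F_\circ$ by Theorem \ref{lift} and arrange the lifts in a column, which is a contraction. Let $X_m$ be $\rho^m$ times its homogeneous part of degree $m$. Then $\|X_m\| \le \rho^m$. For $|\lambda| \le 1$ the operator $X(\lambda) := \sum\lambda^mX_m$ is a Poisson average of rotations of the column, so it is also a contraction. Put $r_j := e^{-y_j}$ and
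$$ Y_j(\theta) := y_j\sum_m m\,r_j^me^{im\theta}X_m. $$
Because $L_i^*L_l = \delta_{il}I$, each $X_m^*X_{m+s}$ is a homogeneous polynomial of degree $s$ in $L$. So $Y_j(\theta)^*Y_j(\theta)$ lies in the Cuntz-Toeplitz operator system. Explicitly,
$$ Y_j(\theta)^*Y_j(\theta) = \re\sum_{s\ge0}e^{is\theta}Z_{j,s}, \qquad Z_{j,s} := \nu_s\,y_j^2\sum_m m(m+s)r_j^{2m+s}X_m^*X_{m+s}, $$
where $\nu_0=1$ and $\nu_s=2$ for $s \ge 1$. Each $Z_{j,s}$ is homogeneous of degree $s$, with norm at most $y_j^2(1+s)\rho^s$ times a constant depending on $\rho$. The compression of $\sum_sZ_{j,s}$ to $H^2_d$ is therefore multiplication by some $W_j \in \cO$, and $\sum\|W_j\|_M<\infty$. For $g \in H^2_d$,
\begin{equation} \label{rotated}
\re\ip{(e^{i\theta R}W_j)g}{g} = \|Y_j(\theta)g\|^2 \ge \sum_{l=1}^n\|(e^{i\theta R}y_jRD_jf_l)g\|^2,
\end{equation}
where the inequality comes from projecting $Y_j(\theta)g$ onto $H^2_d \otimes \C^n$.

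To prove (i), write
$$ \sigma(x) = xe^{-x}\int_\R\omega(t)e^{itx}\,dt, \qquad \int_\R|\omega(t)|^2(1+t^2)\,dt \le C\|\sigma\|_{C^2}^2. $$
This is possible by Plancherel's theorem, since $e^x\sigma(x)/x$ is supported in $[-4K,4K]$ and has $C^1$ norm at most $C\|\sigma\|_{C^2}$. Then
$$ \sigma(y_jR)f_l = \int_\R\omega(t)\,e^{ity_jR}y_jRD_jf_l\,dt \qquad \mbox{and} \qquad V_j = \int_\R e^{ity_jR}W_j\,\frac{dt}{\pi(1+t^2)}. $$
The Cauchy-Schwarz inequality and (\ref{rotated}) give $\|(\sigma(y_jR)f_l)g\|^2 \le C\|\sigma\|_{C^2}^2\re\ip{V_jg}{g}$. Applying this to the $n$ entries of $G$ proves (i).

To prove (ii), let $\|g\|=1$. Put $u(\lambda) := X(\lambda)g$ and $e(\lambda) := (1-r_j^2)^{1/2}/(1-r_j\lambda)$. Then $\|u(\lambda)\| \le 1$, so both $e$ and $eu$ have norm at most $1$ in the Hardy space of the disk. For $l \ge j$, the Poisson kernel of radius $r_jr_l$ is at most $2|e(r_le^{i\theta})|^2$. Writing $\lambda = r_le^{i\theta}$, we obtain from (\ref{rotated})
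\begin{align*}
0 \le \re\ip{(D_jV_l)g}{g} &\le 2y_l^2\int\|\lambda\,e(\lambda)u'(\lambda)\|^2\frac{d\theta}{2\pi} \\
&\le 4y_l^2\int\Big(\|\lambda(eu)'(\lambda)\|^2 + |\lambda e'(\lambda)|^2\Big)\frac{d\theta}{2\pi}.
\end{align*}
Now sum over $l$, using Parseval's identity and
\begin{equation} \label{LP}
\sup_{m \ge 0}\ \sum_{l \ge 0}(y_lm)^2e^{-2y_lm} < \infty. \qedhere
\end{equation}
\end{proof}

\subsection{Damping}

Let $\Lambda \ge 1$ be a parameter. Constants that may depend on $\Lambda$, as well as on $n$ and $\delta$, are written $C_\Lambda$. Define the contractive multipliers $a_j$ and the quantities $\Delta_j$ by
$$ a_j := e^{-\Lambda V_j} = D_j\big(e^{-\Lambda W_j}\big), \qquad \Delta_j(G) := \big(\|G\|^2 - \|a_jG\|^2\big)^{1/2}. $$
Lemma \ref{schwarz} and the product rule show that, for scalar or column $G$ with entries in $\cO$,
\begin{equation} \label{leibniz}
y_j\|(Ra_j)G\| \le C_0\Delta_j(G), \qquad \|a_jG\|_{(j)} \le \|G\|_{(j)} + C_0\Delta_j(G).
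\end{equation}
The constant in (\ref{leibniz}) does not grow with $\Lambda$. On the other hand, damping makes the variation of $F$ at scale $j$ small.

\begin{lemma} \label{damp}
Let $\sigma$ be admissible and $\phi := \sigma(y_jR)F$. For every column $G \in \cO^n$,
$$ \|a_j\phi G\|_{(j)} \le C\|\sigma\|_{C^2}\Lambda^{-1/2}\big(\Delta_j(G) + \|G\|_{(j)}\big). $$
\end{lemma}
\begin{proof}
Assume $\|\sigma\|_{C^2}=1$ and let $a := e^{-\Lambda V_j/2}$. For $0 \le t \le \Lambda/2$ we have $\|\phi aG\| \le \|\phi e^{-tV_j}G\|$, since multipliers commute. By Proposition \ref{herglotz}(i),
$$ \Lambda\|\phi aG\|^2 \le C\int_0^{\Lambda/2}2\re\ip{V_je^{-tV_j}G}{e^{-tV_j}G}\,dt = C\big(\|G\|^2 - \|aG\|^2\big). $$
Hence, for every $G$,
$$ \|\phi aG\| \le C\Lambda^{-1/2}\Delta_j(G) \le C\Lambda^{-1/2}\|G\|. $$
The same holds with $y_jR\phi$ in place of $\phi$, because $x\sigma(x)$ is admissible. Apply these bounds to the three terms of
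$$ y_j(1+R)(a^2\phi G) = a\,(y_jR\phi)\,aG + a\,\phi a\,y_j(1+R)G + 2\phi a\,y_j(Ra)G. $$
In the last term, $y_j\|(Ra)G\| \le C_0\Delta_j(G)$ by Lemma \ref{schwarz}.
\end{proof}

\section{The corona problem in $H^2_d$} \label{corona}

Let $N_j := K2^j$. We say that a function has \emph{order greater than $N$} if its homogeneous parts of degree at most $N$ vanish. This property is preserved under multiplication by analytic functions. Fix a smooth $\chi : \R \to [0,1]$, supported in $[-2K,2K]$ and equal to $1$ on $[-K,K]$. Put
$$ T_j := \chi(y_jR), \qquad F^{[j]} := T_jF, \qquad \sigma_t(x) := e^{itx}\chi(x/2) - \chi(x). $$
Then $F - F^{[j]}$ has order greater than $N_j$. Each $\sigma_t$ is admissible, $\|\sigma_t\|_{C^2} \le C(1+t^2)$, and
\begin{equation} \label{sigma}
e^{ity_jR}F^{[j+1]} - F^{[j]} = \sigma_t(y_jR)F.
\end{equation}

Three lemmas are needed. The first solves the equation at one scale.

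\begin{lemma} \label{onescale}
Let $e \in \cO$. If $j \ge 1$, assume that $e$ has order greater than $N_{j-1}$. Then there is a polynomial column $g$ such that $e' := e - F^{[j]}g$ has order greater than $N_j$, and
\begin{gather}
\|g\|_{(j)} + y_j^{-1}\|(1+R)^{-1}g\| \le C\|e\|_{(j)}, \label{gbound} \\
\|a_je'\|_{(j)} \le \big(\tfrac54 + C\Lambda^{-1/2}\big)\|e\|_{(j)}. \label{ebound}
\end{gather}
\end{lemma}
\begin{proof}
The hypothesis gives $\|e\| \le \|e\|_{(j)}$. Write $e = e^- + e^+$, where $e^-$ is the Taylor polynomial of degree $N_j$. Let $A$ be as in Theorem \ref{bergman}. Since $c_A(m)$ is comparable to $(1+m)^{A-1}$, we have $\|e^-\|_A^2 \le CN_j^{1-A}\|e\|^2$. (For $j=0$ this holds because $N_0=K$.) By that theorem there is a column $U$ with
$$ FU = e^-, \qquad \|U\|_A^2 \le CN_j^{1-A}\|e\|^2. $$
Let $U'$ be its Taylor polynomial of degree $2N_j$. As $A \ge 3$,
$$ \|(1+R)^{-1}U'\|^2 \le CN_j^{A-3}\|U\|_A^2 \le Cy_j^2\|e\|^2. $$
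The bound on the degree then gives $\|U'\| + \|U'\|_{(j)} \le C\|e\|$. So $g := T_jU'$ satisfies (\ref{gbound}). Since $F^{[j]}g$ agrees with $FU$ in degrees at most $N_j$, the function $e'$ has order greater than $N_j$.

Similarly $F^{[j+1]}U'$ agrees with $FU$ in degrees at most $2N_j$, and so $T_j(F^{[j+1]}U') = e^-$. Write $\chi(x) = \int\hat\chi(t)e^{itx}dt$, where $\hat\chi$ is a Schwartz function. Rotations are multiplicative, so (\ref{sigma}) gives
$$ e' - e^+ = T_j(F^{[j+1]}U') - F^{[j]}T_jU' = \int_\R\hat\chi(t)\,\big(\sigma_t(y_jR)F\big)\big(e^{ity_jR}U'\big)\,dt. $$
By Lemma \ref{damp},
$$ \|a_j(e'-e^+)\|_{(j)} \le C\Lambda^{-1/2}\big(\|U'\| + \|U'\|_{(j)}\big) \le C\Lambda^{-1/2}\|e\|_{(j)}. $$
Finally $\|e^+\| \le K^{-1}\|e^+\|_{(j)}$. So (\ref{leibniz}) gives $\|a_je^+\|_{(j)} \le (1+C_0/K)\|e\|_{(j)} \le \frac54\|e\|_{(j)}$, and (\ref{ebound}) follows.
\end{proof}

The second lemma says that corrections made at different scales remain almost orthogonal after damping, with a constant independent of $\Lambda$.

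\begin{lemma} \label{energy}
Let $g_j$ be polynomial columns with $\|g_j\|_{(j)} + y_j^{-1}\|(1+R)^{-1}g_j\| \le t_j$. Define $G_0 := 0$ and $G_{j+1} := a_j(G_j+g_j)$. Then for every $J$,
$$ \|G_J\|^2 + \sum_{j<J}\Big(\Delta_j(G_j+g_j)^2 + \|G_j+g_j\|_{(j)}^2\Big) \le C\sum_{j<J}t_j^2. $$
\end{lemma}
\begin{proof}
Let $x_j := \|G_j\|_{(j)}$ and $s_j := \Delta_j(G_j+g_j)$. Write $|x|$, $|s|$, $|t|$ for the $\ell^2$ norms of these sequences over $0 \le j<J$. Since $\|\cdot\|_{(j+1)} = \frac12\|\cdot\|_{(j)}$, (\ref{leibniz}) gives $x_{j+1} \le \frac12(x_j + t_j + C_0s_j)$. As $x_0=0$, it follows that $|x| \le |t| + C_0|s|$.

By the hypothesis, $|\ip{G_j}{g_j}| \le x_jt_j$ and $\|g_j\| \le t_j$. Hence
$$ \|G_{j+1}\|^2 + s_j^2 = \|G_j+g_j\|^2 \le \|G_j\|^2 + 2x_jt_j + t_j^2. $$
Summing gives $\|G_J\|^2 + |s|^2 \le 3|t|^2 + 2C_0|s||t|$. Thus $\|G_J\|$, $|s|$ and $|x|$ are all at most $C|t|$.
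\end{proof}

The third lemma compensates in advance for the damping, so that the limit of the construction is a prescribed function.

\begin{lemma} \label{target}
For every polynomial $h$ there are polynomials $u_j$ with $u_j \to h$ in $H^2_d$, such that $h_j := u_{j+1} - a_ju_j$ has order greater than $N_j$ and
$$ \|u_0\|_{(0)}^2 + \sum_{j\ge0}\|h_j\|_{(j)}^2 \le C_\Lambda\|h\|^2. $$
\end{lemma}
\begin{proof}
Let $\Phi_j := \prod_{l \ge j}a_l$ and $w_j := h/\Phi_j$. Let $u_j$ be the Taylor polynomial of $w_j$ of degree $N_j$. Since $\sum\|V_l\|_M<\infty$, we have $w_j \to h$, and hence $u_j \to h$. Since $w_{j+1} = a_jw_j$, the function $h_j$ has order greater than $N_j$.

Put $B_j := D_j\Phi_j$. By Proposition \ref{herglotz}(ii),
\begin{equation} \label{Binv}
\|B_j^{-1}\|_M = \Big\|\exp\Big(\Lambda\sum_{l\ge j}D_jV_l\Big)\Big\|_M \le e^{C\Lambda}.
\end{equation}
Consider $v_j := D_j(\Phi_jh)$ and $v_j' := D_{j+1}v_{j+1}$. As $D_j = D_{j+1}^2$, we have $v_j = (D_ja_j)v_j'$. Therefore
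$$ \|v_j\| \le \|v_j'\| \le \|v_{j+1}\| \le \|h\|. $$
So the numbers $p_j := (\|v_{j+1}\|^2 - \|v_j\|^2)^{1/2}$ satisfy $\sum p_j^2 \le \|h\|^2$.

The inequality $x^2e^{-2x} \le 1-e^{-2x}$, for $x \ge 0$, gives $y_{j+1}\|Rv_j'\| \le p_j$. Lemma \ref{schwarz}, with $\varphi = e^{-\Lambda W_j}$ and $s=2$, gives
$$ y_j\|(Ra_j)v_j'\| \le C_0p_j, \qquad y_j\|(RD_ja_j)v_j'\| \le C_0p_j. $$
In particular $y_j\|Rv_j\| \le Cp_j$.

We transfer these bounds to $D_jw_j = B_j^{-1}D_jh$, using (\ref{Binv}) and the identities
$$ RD_jw_j = 2B_j^{-1}RD_jh - B_j^{-2}Rv_j, \qquad D_jw_j = B_j^{-2}(D_ja_j)v_j'. $$
With (\ref{LP}), the first shows that $\omega_j := y_j\|RD_jw_j\|$ satisfies $\sum\omega_j^2 \le C_\Lambda\|h\|^2$. The second shows that $y_j\|(Ra_j)D_jw_j\| \le C_\Lambda p_j$.

Comparing homogeneous parts, and using $y_jN_j=K$, we have
$$ y_j\|Ru_j\| \le e^K\omega_j, \qquad \|u_j - D_jw_j\| \le e^K\omega_j. $$
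Also $y_j\|Ra_j\|_M \le C_0$ by Lemma \ref{schwarz}, and $h_j(0)=0$. Consequently
$$ \|h_j\|_{(j)} \le 2y_j\big(\|Ru_{j+1}\| + \|Ru_j\| + \|(Ra_j)u_j\|\big) \le C(\omega_{j+1} + \omega_j) + C_\Lambda p_j. $$
Finally, $\|u_0\|_{(0)} \le C\|D_0w_0\| \le C_\Lambda\|h\|$.
\end{proof}

\begin{prop} \label{surjective}
There is a constant $c = c(n,\delta)>0$ such that $M_FM_F^* \ge c^2I$ on $H^2_d$.
\end{prop}
\begin{proof}
Let $h$ be a polynomial, and take $u_j$ and $h_j$ from Lemma \ref{target}. We construct columns $G_j \in \cO^n$ and errors $e_j \in \cO$ such that
\begin{equation} \label{invariant}
F^{[j]}G_j + e_j = u_j,
\end{equation}
where $e_j$ has order greater than $N_{j-1}$ for $j \ge 1$. Start with $G_0 := 0$ and $e_0 := u_0$. Given $G_j$ and $e_j$, apply Lemma \ref{onescale} to $e_j$ to obtain $g_j$ and $e_j'$, and set
$$ G_{j+1} := a_j(G_j+g_j), \qquad e_{j+1} := a_je_j' - \big(F^{[j+1]} - F^{[j]}\big)G_{j+1} + h_j. $$
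Each of the three terms of $e_{j+1}$ has order greater than $N_j$. Moreover
$$ F^{[j+1]}G_{j+1} + e_{j+1} = a_j\big(F^{[j]}G_j + F^{[j]}g_j + e_j'\big) + h_j = a_ju_j + h_j = u_{j+1}. $$

Let $\epsilon_j := \|e_j\|_{(j)}$. Estimate the first term of $e_{j+1}$ by (\ref{ebound}). Estimate the second by Lemma \ref{damp}, using (\ref{sigma}) with $t=0$. Since $\|\cdot\|_{(j+1)} = \frac12\|\cdot\|_{(j)}$,
$$ \epsilon_{j+1} \le \tfrac58\epsilon_j + C\Lambda^{-1/2}\Big(\epsilon_j + \Delta_j(G_j+g_j) + \|G_j+g_j\|_{(j)}\Big) + \|h_j\|_{(j)}. $$
By (\ref{gbound}), Lemma \ref{energy} applies with $t_j = C\epsilon_j$. So the finite quantities $E_J := (\sum_{j\le J}\epsilon_j^2)^{1/2}$ satisfy
$$ E_J \le \big(\tfrac58 + C\Lambda^{-1/2}\big)E_J + C_\Lambda\|h\|, \qquad \|G_J\| \le CE_J. $$
Now fix $\Lambda$, depending only on $n$ and $\delta$, so that $C\Lambda^{-1/2} \le 1/8$. Then $E_J + \|G_J\| \le c^{-1}\|h\|$ for all $J$, where $c = c(n,\delta)>0$.

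In particular $\|e_j\| \le \epsilon_j \to 0$. Also $\|F - F^{[j]}\|_M \to 0$, because the entries of $F$ belong to $\cO$. So (\ref{invariant}) shows that $FG_j \to h$. For every $\psi \in H^2_d$ it follows that
$$ |\ip{h}{\psi}| = \lim_j|\ip{G_j}{M_F^*\psi}| \le c^{-1}\|h\|\,\|M_F^*\psi\|. $$
The polynomials are dense, so $\|M_F^*\psi\| \ge c\|\psi\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $1 \le d \le \infty$ and let $F$ be any $\delta$-corona row of length $n$. By Theorem \ref{toeplitz}, it is enough to show that $(F(z)F(w)^* - c^2)k(z,w)$ is a positive kernel, with $c$ as in Proposition \ref{surjective}. Positivity is tested on finite sets. A finite set lies in the ball of a finite dimensional subspace, and the restriction of $F$ to that ball is again a $\delta$-corona row. Proposition \ref{surjective} gives the required positivity for $F(\rho z)$ on this ball. Let $\rho \to 1$.
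\end{proof}

\subsection{Summary}

The following statement collects the qualitative forms of the result.

\begin{thm} \label{summary}
Let $1 \le d \le \infty$ and let $F = (f_1,\dots,f_n)$ have entries in $H^\infty_d$. The following are equivalent:
\begin{enumerate}
\item $\inf_{z\in\B^d}|F(z)|>0$.
\item The $f_i$ generate $H^\infty_d$ as an ideal.
\item $M_F$ maps $H^2_d\otimes\C^n$ onto $H^2_d$.
\item No character of $H^\infty_d$ annihilates every $f_i$.
\end{enumerate}
Consequently the point evaluations at $\B^d$ are dense in the maximal ideal space of $H^\infty_d$. The joint spectrum of $F$ in $H^\infty_d$ is the closure of $F(\B^d)$, and the spectral radius of a multiplier is its supremum norm.
\end{thm}
\begin{proof}
Theorem \ref{main} gives (1)$\Rightarrow$(2), and (2)$\Rightarrow$(3) is clear. Applying $M_F^*$ to kernel functions gives (3)$\Rightarrow$(1). Gelfand theory gives (2)$\Leftrightarrow$(4).

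If a character $\omega$ were not in the closure of $\B^d$, there would be finitely many multipliers $f_i$ with $\sum|f_i(z)-\omega(f_i)|$ bounded below on $\B^d$. This contradicts (1)$\Rightarrow$(4). The statements about spectra follow.
\end{proof}

The corona theorem can fail for a complete Nevanlinna-Pick space on its own domain. It always holds relative to the ambient ball.

\begin{cor}
Let $1 \le d \le \infty$, let $u : X \to \B^d$ be any map, and let $\mathcal{K}$ be the space on $X$ with kernel $k(u(x),u(x'))$. Multipliers $\phi_1,\dots,\phi_n$ of $\mathcal{K}$ generate $\mathrm{Mult}(\mathcal{K})$ as an ideal if and only if there are $f_0,\dots,f_n \in H^\infty_d$ with
$$ f_0\circ u = 0, \qquad f_i\circ u = \phi_i \quad (1 \le i \le n), \qquad \inf_{z\in\B^d}\sum_{i=0}^n|f_i(z)|>0. $$
\end{cor}
\begin{proof}
The map $f \mapsto f\circ u$ takes $H^\infty_d$ onto $\mathrm{Mult}(\mathcal{K})$ \cite{AM00}. Sufficiency therefore follows from Theorem \ref{summary}. Conversely, if $\sum\phi_i\psi_i=1$, lift $\phi_i$ and $\psi_i$ to $f_i$ and $g_i$, and take $f_0 = 1-\sum f_ig_i$.
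\end{proof}

The case of one function gives a pointwise criterion for domination of Aleksandrov-Clark functionals. Recall from \cite[Section 2]{JM} that the non-commutative Herglotz formula is an additive, positively homogeneous bijection from Herglotz-Schur functions, modulo imaginary constants, onto the positive functionals on the symmetrized operator system. The functional $\mu_b$ corresponds to $H_b = (1+b)/(1-b)$. The functional $\mu_0$ plays the role of Lebesgue measure.

\begin{cor}
Let $d<\infty$, $\|b\|_M \le 1$, and $|1-b| \ge \delta$ on $\B^d$. Then $\|H_b\|_M \le C$ and $\mu_b \le C\mu_0$, where $C$ depends only on $\delta$.
\end{cor}
\begin{proof}
The first bound is Theorem \ref{main} applied to $(1-b)/2$. It implies that $C - H_b$ is a Herglotz-Schur function. The corresponding positive functional is $C\mu_0 - \mu_b$.
\end{proof}

\section{Examples: Quadratic forms} \label{examples}

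In the disk the corona constant for a single function is $1/\delta$. A quadratic polynomial already shows that the dimension-free constant is much larger.

\begin{eg}
Let $q := d^{-1/2}(z_1^2+\dots+z_d^2)$. Then $\|q\|_M = \|q\| = 1$, while $|q| \le d^{-1/2}$ on $\B^d$. The $m$th power of the operator $\sum\partial_j^2$ takes $(\sum z_j^2)^m$ to the constant $4^m\,m!\prod_{i<m}(d/2+i)$. Hence
$$ \|q^m\|^2 = \frac{4^m\,m!}{d^m\,(2m)!}\prod_{i=0}^{m-1}\Big(\frac d2+i\Big) \ge \frac{2^m\,m!}{(2m)!} \ge \frac{1}{2^m\,m!}. $$
Let $0<\delta \le 1/4$, $d \ge \delta^{-2}$ and $f := 2\delta - q/2$. Then $\|f\|_M \le 1$ and $|f| \ge \delta$ on $\B^d$. The powers of $q$ are orthogonal, so
$$ \|1/f\|_M^2 \ge \|1/f\|^2 = \frac{1}{4\delta^2}\sum_{m\ge0}\frac{\|q^m\|^2}{(4\delta)^{2m}} \ge \exp\Big(\frac{1}{32\delta^2}\Big). $$
Thus $C(1,\delta) \ge \exp(\delta^{-2}/64)$.
\end{eg}

We do not know whether $\log C(n,\delta)$ can be taken of order $\delta^{-2}$, or whether the constant can be chosen independent of $n$.

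\end{document}
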